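\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\G{{\bf G}}
\def\T{{\cal T}}
\def\D{{\cal D}}
\def\Q{{\cal Q}}
\def\H{{\rm H}}
\def\Pic{{\rm Pic\,}}
\def\Hom{{\rm Hom}}
\def\Tr{{\rm Tr}}
\def\N{{\rm N}}
\def\Nrd{{\rm Nrd}}
\def\ord{{\rm ord}}
\def\dv{{\rm div}}
\def\ov{\overline}
\def\la{\lambda}

\title{On the rationality of universal torsors\\ over singular cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Colliot-Th\'el\`ene and Sansuc asked whether a universal torsor over a smooth projective geometrically rational surface is rational, or at least stably rational, as soon as it has a rational point (\cite{CS}, 2.8). For a long time the main evidence came from Ch\^atelet surfaces \cite{CSS}. This case already led to the first stably rational varieties which are not rational \cite{BCSS}. Recently Tschinkel and Zhang \cite{TZ} gave a positive answer for smooth del Pezzo surfaces of degree $4$. Scavia, Tschinkel and Zhang \cite{STZ} then found counterexamples among conic bundles with at least six singular fibres, and among del Pezzo surfaces of degrees $2$ and $1$. Thus the borderline is in degree $3$.

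The same question can be asked for a del Pezzo surface $X$ with Du Val singularities. One replaces the Picard group by the divisor class group, that is, one considers universal torsors over the smooth locus $U$ of $X$. Geometrically, these are open subsets of the spectrum of the Cox ring of $X$. They differ from the universal torsors over the minimal resolution $\tilde X$: a universal torsor over $U$ is obtained from one over $\tilde X$ by fixing the values of the coordinates attached to the $(-2)$-curves.

Consider, for instance, a cubic surface whose only singular point is a node. Then $\tilde X$ is the blowing-up of $\P^2$ in six points of a conic $q=0$, and its universal torsors are rational for trivial reasons. The torsors over $U$, on the other hand, are birational to the hypersurfaces
\begin{equation}
q(u_1,u_2,u_3)=c\,\N_{L/k}(m), \label{norm}
\end{equation}
where $L$ is the \'etale algebra of the six points. The birational classification of singular cubic surfaces, for which see Coray and Tsfasman \cite{CTs}, does not tell us whether such a variety is stably rational. Earlier work on the torsors and Cox rings attached to these surfaces, such as \cite{HB}, \cite{HT} and \cite{DHHKL}, is concerned with their equations and with counting points.

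In this paper we answer the question for all singular surfaces of degree at least $3$. Theorem \ref{main} says that {\it if $X$ is a singular normal cubic surface, not a cone, over a field of characteristic $0$, and $\T$ is a universal torsor over its smooth locus with a rational point, then $\T\times\A^3$ is rational}. No condition is imposed on the Galois action. Surfaces of higher degree are treated in Corollary \ref{c1}. Our proof needs the singular points, and we do not settle the original question for smooth cubic surfaces.

There are two constructions. The first is based on Manin's composition of points \cite{M}. It shows that $X\times\T$ is birational to the quotient of $\T\times\T$ by the diagonal action of the structure group. The equations of this quotient involve only the `ratio' of two points of $X$. When $X$ has a rational node, or four singular points, this ratio can be made an element of an algebra, and the equations can then be solved.

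The second construction starts from the fact that a general tangent plane section of $X$ lifts to a straight line in a suitable torsor. If $X$ has two or three conjugate singular points and is not toric, the torsor is essentially an intersection of two or three quadrics, and we project from this line. In the case of three quadrics this gives a quadric bundle, as in Beauville \cite{B}. It has a section by Springer's theorem; compare the rationality constructions of Hassett, Pirutka and Tschinkel \cite{HPT}.

Section 1 contains the notation and the equations of torsors. The two constructions are prepared in Sections 2 and 3, and applied in Section 4.

\section{Review of the equations of torsors}

\noindent{\it Notation}\, Let $k$ be a field of characteristic $0$, let $\ov k$ be an algebraic closure of $k$, and let $\Gamma={\rm Gal}(\ov k/k)$. For a $k$-variety $Y$ we write $\ov Y=Y\times_k\ov k$. The words `rational' and `birational' always refer to the ground field.

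Until Corollary \ref{c1}, $X\subset\P^3_k$ is a singular normal cubic surface which is not a cone, given by a cubic form $F$. Equivalently, $X$ is a singular del Pezzo surface of degree $3$ with Du Val singularities. The surface $\ov X$ has at most four singular points and contains finitely many lines \cite{BW}.

Let $U$ be the smooth locus of $X$. We have $\ov k[U]^*=\ov k^*$, and $\Pic\ov U$ is finitely generated, possibly with torsion. Let $S$ be the $k$-group of multiplicative type with character group $\hat S=\Pic\ov U$. A {\it universal torsor} is an $S$-torsor $\T\to U$ whose type $\hat S\to\Pic\ov U$ is the identity. Since its type is injective, $\T$ is geometrically integral. For a field extension $K/k$ and $x\in U(K)$ we denote by $\T(x)\in\H^1(K,S)$ the class of the fibre over $x$. For any $x\in U(k)$ there is a universal torsor with $\T(x)=0$. We refer to \cite{CS} and \cite{Sk} for these facts.

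\medskip

\noindent{\it Passage to the cone}\, Let $U_a\subset\A^4\setminus\{0\}$ be the punctured affine cone over $U$, and let $h\in\Pic\ov U$ be the class of a plane section. Then $\ov k[U_a]^*=\ov k^*$ and $\Pic\ov U_a=\Pic\ov U/\Z h$. Let $S_0$ be the kernel of the character $h:S\to\G_m$.

The quotient $\T/S_0$ is a $\G_m$-torsor over $U$ of class $h$. Since $\Pic U$ injects into $\Pic\ov U$, we can identify this quotient with $U_a$ as a $U$-scheme. The pull-back of $\T$ to $U_a$ is induced from the $S_0$-torsor $\T\to U_a$. Hence the type of the latter is the natural isomorphism $\hat S_0=\Pic\ov U/\Z h\to\Pic\ov U_a$, so that $\T\to U_a$ is again a universal torsor. We set
$$\D=(\T\times\T)/S_0,$$
where $S_0$ acts diagonally. This is a geometrically integral variety.

Let $\Sigma$ be a $\Gamma$-stable set of lines on $\ov X$. Each line $\ell$ defines a prime divisor on $\ov U_a$, also denoted by $\ell$. Let $V\subset U_a$ be the complement to the divisors $\ell\in\Sigma$. We call $\Sigma$ {\it admissible} if $\Pic\ov V=0$. Let $\A^\Sigma$ be the $k$-vector space whose coordinates over $\ov k$ are $m_\ell$, $\ell\in\Sigma$, permuted by $\Gamma$ in the same way as the lines. Let $M\subset\A^\Sigma$ be the torus on which all the $m_\ell$ are non-zero. It is a rational variety.

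\begin{lem} \label{eq}
Let $\Sigma$ be admissible, and let $v_0\in V(k)$ be the image of a $k$-point of $\T$. Then the inverse image $\T_V$ of $V$ in $\T$ is isomorphic to the subvariety of $V\times M$ given by
\begin{equation}
g(v)=g(v_0)\prod_{\ell\in\Sigma}m_\ell^{\ord_\ell(g)},\qquad g\in\ov k[V]^*.
\label{T}
\end{equation}
The inverse image $\D_V$ of $V\times V$ in $\D$ is isomorphic to the subvariety of $V\times V\times M$ given by
\begin{equation}
g(v)=g(v')\prod_{\ell\in\Sigma}m_\ell^{\ord_\ell(g)},\qquad g\in\ov k[V]^*.
\label{D}
\end{equation}
\end{lem}
{\em Proof} Let $R$ be the torus with character group $\ov k[V]^*/\ov k^*$. The sequence
$$0\to\ov k[V]^*/\ov k^*\to\Z^\Sigma\to\Pic\ov U_a\to0$$
is exact, and its dual is an $S_0$-torsor $\pi:M\to R$. By the local description of torsors (\cite{CS}, 2.3, or \cite{Sk}, Thm. 4.3.1), $\T_V$ is the pull-back of $\pi$ by a morphism $\phi:V\to R$ such that $\phi^*$ is a section of $\ov k[V]^*\to\ov k[V]^*/\ov k^*$. As $\phi(v_0)\in\pi(M(k))$, after a translation in $M$ we can assume that $\phi(v_0)=1$. This gives (\ref{T}). It follows that $\D_V$ is the pull-back of $\pi$ by $(v,v')\mapsto\phi(v)\phi(v')^{-1}$, which gives (\ref{D}). QED

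\medskip

In (\ref{T}) and (\ref{D}) it is enough to let $g$ run through a set of generators of $\ov k[V]^*/\ov k^*$.

\section{Chords and tangents}

\begin{lem} \label{chord}
Let $\T\to U$ be a universal torsor. There is a class $c\in\H^1(k,S)$ with the following property. If $K/k$ is a field extension, and a line in $\P^3_K$ meets $X_K$ in exactly three points $x,y,z$, all of which are in $U(K)$, then
$$\T(x)+\T(y)+\T(z)=c_K.$$
\end{lem}
{\em Proof} Let $B$ be the open subset of the Grassmannian of lines in $\P^3$ formed by the lines which are not contained in $X$ and avoid its singular points. The complement to $B$ has codimension $2$. Hence $\ov k[B]^*=\ov k^*$, and $\Pic\ov B=\Z$ is generated by ${\cal O}(1)$.

The scheme $I\subset B\times U$ of incident pairs is finite and flat of degree $3$ over $B$. Pull back $\T$ to $I$, and let $\tau\in\H^1(B,S)$ be the trace of the resulting class. The trace commutes with base change (\cite{SGA}, XVII, 6.3), so the sum in the statement is the value of $\tau$ at a $K$-point of $B$.

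We have the exact sequence (\cite{CS}, Thm. 1.5.1)
$$0\to\H^1(k,S)\to\H^1(B,S)\to\Hom_\Gamma(\hat S,\Z).$$
An element of the last group is a homomorphism $\G_m\to S$. It is the type of the torsor induced by this homomorphism from the $\G_m$-torsor of class ${\cal O}(1)$. Such a torsor is trivial at every $K$-point, and $\tau$ differs from one of them by a class $c\in\H^1(k,S)$. QED

\begin{prop} \label{move}
Let $\T\to U$ be a universal torsor with a $k$-point.

{\rm (i)} For any $y\in U(k)$ the variety $\T$ is birational to the universal torsor whose fibre over $y$ is trivial.

{\rm (ii)} The variety $\D$ is birational to $\T\times X\times\A^1$.
\end{prop}
{\em Proof} Choose $x_0\in U(k)$ with $\T(x_0)=0$. Let $K/k$ be a field extension, and let $y\in U(K)$. A general line through $y$ avoids the singular points and meets $X_K$ in two further distinct points. Exchanging these two points defines a birational involution $t_y$ of $X_K$. Let $x$ be the generic point of $X_K$. Two applications of Lemma \ref{chord} give
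\begin{equation}
\T(t_yt_{x_0}(x))=c-\T(y)-\big(c-\T(x_0)-\T(x)\big)=\T(x)-\T(y)
\label{diff}
\end{equation}
in $\H^1(K(X),S)$.

For $K=k$ the right hand side is the class of the generic fibre of the twist of $\T$ which is trivial over $y$. Since $t_yt_{x_0}$ is birational, this proves (i).

Now let $K=k(X)$, and let $y$ be the generic point of $X$. The right hand side of (\ref{diff}) is the class of the generic fibre of the $S$-torsor $(\T\times\T)/S\to U\times U$. The left hand side is the class of the generic fibre of the pull-back of $\T\times U\to U\times U$ by the birational map $(x,y)\mapsto(t_yt_{x_0}(x),y)$. Hence $(\T\times\T)/S$ is birational to $\T\times X$. Finally, $\D$ is a $\G_m$-torsor over $(\T\times\T)/S$. QED

\begin{lem} \label{line}
Let $\Sigma$ be admissible, and let $\T\to U$ be a universal torsor with a $k$-point. After replacing $\T$ by a universal torsor birational to it, we can assume the following.

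{\rm (i)} Some $k$-point of $\T$ lies over a point $v_0\in V(k)$, so that Lemma $\ref{eq}$ applies.

{\rm (ii)} There is a $k$-linear map $\mu:\A^2\to\A^\Sigma$ whose coordinates $\mu_\ell$ are non-zero and pairwise non-proportional, and whose image is contained in the closure of the image of the projection $\T_V\to M$.
\end{lem}
{\em Proof} An irreducible cubic surface which is not a cone and has a smooth $k$-point is unirational \cite{K}. Thus $U(k)$ is dense in $U$.

Choose a finite subset of $X(\ov k)$ which contains the singular points, the intersection points of distinct lines, and a point of every line. Since $X$ is not a cone, the polar quadric of any point of $\P^3$ is non-zero, and so does not contain $X$. Hence there is a point $p\in U(k)$, lying on no line, whose tangent plane avoids our finite set.

The section $C$ of $X$ by this plane lies in $U$ and contains no line. It is therefore a geometrically integral plane cubic, singular at $p$. Projection from $p$ identifies its normalization with $\P^1_k$. The map $\P^1_k\to C$ is given by cubic forms, and these define a morphism $\nu:\A^2\setminus\{0\}\to U_a$. Each line of $\ov X$ meets $C$ transversally in a single smooth point of $C$, and different lines give different points.

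Choose $a\in\A^2(k)\setminus\{0\}$ such that $\nu(a)\in V$. By Proposition \ref{move} (i) we can assume that $\T$ has a $k$-point over the image of $\nu(a)$ in $U$. Multiplying $\nu$ by a constant, we arrange that this point lies over $v_0=\nu(a)$. This gives (i).

For $\ell\in\Sigma$ let $\mu_\ell$ be the linear form on $\A^2$ with divisor $\nu^*\ell$, normalized by $\mu_\ell(a)=1$. These forms are pairwise non-proportional. They are permuted by $\Gamma$ in the same way as the lines, so they define a $k$-linear map $\mu$. For $g\in\ov k[V]^*$ the rational functions $g\circ\nu$ and $g(v_0)\prod\mu_\ell^{\ord_\ell(g)}$ on $\A^2$ have the same divisor and the same value at $a$. Hence they are equal. Thus $(\nu,\mu)$ satisfies (\ref{T}) on a dense open subset of $\A^2$, which proves (ii). QED

\section{Intersections of quadrics containing a line}

Let $E$ be a $k$-vector space of dimension $n$, and let $Q$ be a vector space of quadratic forms on $E$. We assume that their common zero set $W\subset E$ is geometrically irreducible and contains a $2$-dimensional subspace $\Lambda$ defined over $k$. Let $b_q(v,w)=q(v+w)-q(v)-q(w)$. For a geometric point $v$ of $E$ consider the pairing
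$$\beta_v:\ov Q\times\ov\Lambda\to\ov k,\qquad \beta_v(q,w)=b_q(v,w).$$
It depends only on $v$ modulo $\Lambda$, and we have
\begin{equation}
q(v+w)=q(v)+\beta_v(q,w),\qquad w\in\ov\Lambda. \label{lin}
\end{equation}

\begin{lem} \label{two}
If $\dim Q=2$ and $\beta_v$ is non-degenerate for some $v\in\ov E$, then $W$ is rational.
\end{lem}
{\em Proof} By (\ref{lin}) the projection $W\to E/\Lambda$ is an isomorphism over the non-empty open set on which $\beta_v$ is non-degenerate. QED

\begin{prop} \label{three}
Suppose that $\dim Q=3$, $n\geq7$ and $\dim W=n-3$. Assume the following conditions:

{\rm (a)} every non-zero $q\in\ov Q$ has rank at least $5$, and a general one has rank $n$;

{\rm (b)} the radical of every non-zero $q\in\ov Q$ meets $\ov\Lambda$ only in $0$;

{\rm (c)} the pairing $\beta_v$ has rank $2$ for some $v\in W(\ov k)$;

{\rm (d)} $W$ contains a $3$-dimensional subspace defined over an extension $L/k$ of odd degree.

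\noindent Then $W$ is rational.
\end{prop}
{\em Proof} By (b) the spaces $\Lambda^{\perp_q}/\Lambda$ form a vector bundle of rank $n-4$ over $\P(Q)=\P^2$. The form $q$ is the orthogonal sum of two hyperbolic planes and the form $q'$ which it induces on $\Lambda^{\perp_q}/\Lambda$. Let $\Q$ be the hypersurface $q'=0$ in the total space of this bundle. By (a) the form $q'$ is non-zero on every fibre, and is non-degenerate of rank $n-4\geq3$ on the generic fibre. Hence $\Q$ is geometrically integral of dimension $n-3$.

By (d) the generic form $q$ has Witt index at least $3$ over $L(\P^2)$, so $q'$ is isotropic over this field. Springer's theorem \cite{Sp} says that a quadratic form which is isotropic over an extension of odd degree is isotropic. Thus $q'$ is isotropic over $k(\P^2)$, and $\Q$ is rational.

By (c) the pairing $\beta_v$ has rank $2$ on a dense open subset $W^\circ\subset W$. For $v\in W^\circ$ the kernel of $\beta_v$ in $\ov Q$ is spanned by one form $q_v$. We obtain a morphism
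$$W^\circ\to\Q,\qquad v\mapsto([q_v],\ v\bmod\Lambda).$$
It is injective on geometric points. Indeed, if $v\in W^\circ$ and $v+w\in W$ for some $w\in\ov\Lambda$, then $\beta_v(q,w)=0$ for all $q$ by (\ref{lin}), and so $w=0$. Since $\dim W=\dim\Q$ and the characteristic is $0$, this morphism is birational. QED

\section{Torsors over singular cubic surfaces}

\begin{theo} \label{main}
Let $X\subset\P^3_k$ be a singular normal cubic surface which is not a cone, over a field $k$ of characteristic $0$. Let $\T$ be a universal torsor over the smooth locus of $X$. If $\T(k)\not=\emptyset$, then $\T\times\A^3$ is rational over $k$.
\end{theo}

If no singular point is defined over $k$, then $\ov X$ has four singular points, or two conjugate ones, or three conjugate ones. The theorem therefore follows from Propositions \ref{p1}, \ref{p4}, \ref{p2} and \ref{p3} below. In each proof we choose an admissible set $\Sigma$ and take $\T$ and $v_0$ as in Lemma \ref{line}.

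\begin{prop} \label{p1}
If $X$ has a singular $k$-point, then $\T\times\A^3$ is rational.
\end{prop}
{\em Proof} We can write $F=u_0q(u)+f(u)$, where $u=(u_1,u_2,u_3)$, and $q\not=0$ and $f$ are coprime forms of degrees $2$ and $3$. In particular, $X$ is rational. Let $\Sigma$ be the set of lines $q=f=0$. Then $V$ is isomorphic to the open subset $q\not=0$ of $\A^3$. Thus $\Sigma$ is admissible, and $\ov k[V]^*/\ov k^*$ is freely generated by the distinct irreducible factors of $q$ over $\ov k$.

Suppose that $q$ has rank $r\leq2$. Its distinct factors are $r$ independent linear forms, and (\ref{T}) prescribes their values in terms of $m$. Hence the generic fibre of $\T_V\to M$ is an affine subspace of $\A^3$, and $\T$ is rational.

Suppose that $q$ has rank $3$. We identify $\A^3$ with the space $A_0$ of pure quaternions in a quaternion algebra $A$, in such a way that $q$ is proportional to the reduced norm. Let $k_i$ be the residue fields of the closed points of $\P^2$ given by $q=f=0$. These points lie on the conic $q=0$, so each $k_i$ splits $A$. We have $M=\prod R_{k_i/k}(\G_m)$, and (\ref{D}) is the single equation
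$$\Nrd(u)=\Nrd(u')\,\pi(m),\qquad \pi(m)=\prod\N_{k_i/k}(m_i)^{n_i},$$
where $u$ and $u'$ are invertible elements of $A_0$, and the $n_i$ are positive integers.

Replace $u$ by the variable $\gamma=uu'^{-1}\in A$. The equations become
$$\Nrd(\gamma)=\pi(m),\qquad {\rm Trd}(\gamma u')=0.$$
If $\gamma$ is not central, the second equation is a non-zero linear condition on $u'\in A_0$. Hence $\D$ is birational to a vector bundle of rank $2$ over the variety $G$ of pairs $(\gamma,m)$ satisfying the first equation.

The projection $G\to M$ is a torsor under ${\rm SL}_1(A)$. Norms from splitting fields of a central simple algebra are reduced norms. Applying this over $k(M)$, we see that the generic fibre of $G\to M$ has a rational point. So $G$ is birational to $M\times{\rm SL}_1(A)$. It is rational, since ${\rm SL}_1(A)$ is a smooth affine quadric with a $k$-point. Thus $\D$ is rational, and we conclude by Proposition \ref{move} (ii). QED

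\begin{prop} \label{p4}
If $\ov X$ has four singular points, then $\T\times\A^3$ is rational.
\end{prop}
{\em Proof} No three singular points are collinear, for otherwise the partial derivatives of $F$ would vanish on a line. A plane cubic cannot be singular at four points no three of which are collinear. Hence the singular points span $\P^3$.

Let $L$ be the \'etale algebra of these points. We can identify $k^4$ with $L$ so that the singular points are the coordinate points of $L\otimes\ov k=\ov k^4$. Then $F$ has degree at most $1$ in each coordinate, that is, $F=\N(x)\Tr(c/x)$ with $c\in L$. The element $c$ is invertible because $F$ is geometrically irreducible.

Let $\Sigma$ be the set of six lines joining the singular points. The substitution $z=c/x$ identifies $V$ with the variety of invertible elements of trace $0$ in $L$. Thus $X$ is rational, $\Sigma$ is admissible, and $\ov k[V]^*/\ov k^*$ is freely generated by the four coordinates of $z$. In the notation of the proof of Lemma \ref{eq}, we have $R=R_{L/k}(\G_m)$, and (\ref{D}) says that $z=z'\pi(m)$. Eliminating $z$, we see that $\D_V$ consists of the pairs $(z',m)$ with $z'$ invertible and
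$$\Tr(z')=\Tr(\pi(m)z')=0.$$
These linear equations in $z'$ are independent when $\pi(m)$ is not a scalar. This is the case on the dense open subset of $\D_V$ where $z$ and $z'$ are not proportional. Hence $\D$ is birational to $M\times\A^2$, and we conclude by Proposition \ref{move} (ii). QED

\begin{prop} \label{p2}
If $\ov X$ has exactly two singular points, and they are conjugate, then $\T$ is rational.
\end{prop}
{\em Proof} Let $K$ be the quadratic field over which the singular points are defined. Choose coordinates $(y,y',s,t)$ in which these points are $(1,0,0,0)$ and $(0,1,0,0)$. Here $s,t$ are defined over $k$, and $y,y'$ are conjugate linear forms defined over $K$. Then
$$F=l\,yy'+q'y+qy'+f,$$
where $l$, $q$, $q'$, $f$ are forms in $s,t$ of degrees $1$, $2$, $2$, $3$, and $q'$ is conjugate to $q$. As $X$ is not singular along the line $\ell_0$ given by $s=t=0$, we have $l\not=0$. We can assume that $l=t$.

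Suppose first that $q(1,0)\not=0$. Put $Y=ty+q$, $Y'=ty'+q'$ and $P=qq'-tf$, so that $tF=YY'-P$. A multiple root of $P(s,1)$ would give a third singular point. Hence $P$ is proportional to $\prod_{i=1}^4(s-\theta_it)$, where the $\theta_i$ are distinct. We have
$$\dv(t)=2\ell_0+\ell_1,\qquad \dv(s-\theta_it)=\ell_0+D_i+D_i',$$
where $\ell_1$, $D_i$, $D_i'$ are lines. Let $\Sigma$ consist of these ten lines, with corresponding coordinates $m_0,m_1,z_i,z_i'$.

The variety $\ov V$ is the product of the open subset $tP\not=0$ of $\A^2$ and $\G_m$ with coordinate $Y$. So $\Sigma$ is admissible, and $\ov k[V]^*/\ov k^*$ is freely generated by $t$, the $s-\theta_it$, and $Y$. The equation (\ref{T}) for $g=Y$ only serves to eliminate $Y$. With $\sigma=s/m_0$ and $\tau=t/m_0$ the remaining equations are
\begin{equation}
\tau=a_0m_0m_1,\qquad \sigma-\theta_i\tau=a_iz_iz_i',\quad i=1,2,3,4,
\label{2A1}
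\end{equation}
where the $a_i$ are non-zero constants.

Now suppose that $q(1,0)=0$. Replacing $y$ by $y+q/t$, we get $F=tyy'-P$ for a cubic form $P(s,t)$ not divisible by $t$. As before, $P$ has distinct roots $\theta_1,\theta_2,\theta_3$. This time $\dv(t)=3\ell_0$ and $\dv(s-\theta_it)=\ell_0+D_i+D_i'$. The same argument, with these seven lines and with $y$ in place of $Y$, gives the equations
\begin{equation}
\tau=a_0m_0^2,\qquad \sigma-\theta_i\tau=a_iz_iz_i',\quad i=1,2,3.
\label{2A2}
\end{equation}

In the first case let $E$ be the space with coordinates $z_i,z_i'$, and put $q_i=a_iz_iz_i'$ for $i\leq4$. In the second case let $E=\A^\Sigma$, and put $q_i=a_iz_iz_i'$ for $i\leq3$ and $q_4=a_0m_0^2$. Let $n=\dim E$. Elimination of $\sigma$ and $\tau$ gives the condition that $(q_1,\ldots,q_4)$ belongs to a certain plane $\Pi\subset\ov k^4$, on which the four coordinates are pairwise non-proportional. This condition defines a subvariety $W\subset E$. It is the zero set of the $\Gamma$-stable pencil of forms $\sum\la_iq_i$, $\la\in\Pi^\perp$.

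Let $W'\subset W$ be the open subset $\tau q_1q_2q_3q_4\not=0$. By (\ref{2A1}) and (\ref{2A2}), $\T_V$ is isomorphic to $W'\times\G_m$ or to $W'$, respectively. In particular, $W'$ is geometrically irreducible. The fibres of $\ov W\to\Pi$ have dimension $n-4$, so $W\setminus W'$ has dimension at most $n-3$. Every component of $\ov W$ has dimension at least $n-2$. Hence $W$ is geometrically irreducible.

By Lemma \ref{line}, $W$ contains a $2$-dimensional subspace $\Lambda$ defined over $k$, on which $z_1'$ and $z_2'$ are independent. Let $v$ be the vector with $z_1=z_2=1$ and all other coordinates $0$. Then
$$\beta_v\Big(\sum\la_iq_i,\,w\Big)=\la_1a_1z_1'(w)+\la_2a_2z_2'(w).$$
This pairing is non-degenerate, because $\la_1,\la_2$ are coordinates on $\Pi^\perp$. It remains to apply Lemma \ref{two}. QED

\medskip

\noindent{\it Remark} The variety $W$ obtained from (\ref{2A1}) is the intersection of two quadrics which occurs in the descent on Ch\^atelet surfaces, and its rationality goes back to \cite{CSS}.

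\begin{prop} \label{p3}
If $\ov X$ has exactly three singular points, and they are conjugate, then $\T$ is rational.
\end{prop}
{\em Proof} Let $L$ be the cubic field of a singular point. The singular points are not collinear. So we can identify $k^4$ with $L\times k$, with coordinates $(x_1,x_2,x_3,t)$ over $\ov k$, in such a way that they are the first three coordinate points. The form $F$ has degree at most $1$ in each $x_i$ and is not divisible by $t$. After scaling $F$ and translating $x$ by an element of $Lt$ we have
$$F=\N(x)+t^2\,\Tr(bx)+at^3,\qquad b\in L,\ a\in k.$$

If $b=0$, then $a\not=0$. Let $\Sigma$ be the set of three lines in the plane $t=0$. Then $\ov V\simeq\G_m^3$, so $\Sigma$ is admissible and the morphism $\phi:V\to R$ of Lemma \ref{eq} is an isomorphism. Thus $\T_V\simeq M$ is rational.

From now on $b\not=0$, so that $b$ is invertible. Put $y=bx$, and let $r,r'\in\ov k^*$ be the roots of $T^2+aT-\N(b)$. Then
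$$\N(b)F=y_1y_2y_3-rr't^2(y_1+y_2+y_3)+rr'(r+r')t^3.$$
We have $r\not=r'$, since otherwise $y_1=y_2=y_3=rt$ would be a fourth singular point. Put $z_i=y_i-rt$ and $z_i'=y_i-r't$. Expanding the products, one checks that
$$(r'-r)\N(b)F=r'z_1z_2z_3-rz_1'z_2'z_3'.$$

In the rest of the proof $\{i,j,l\}=\{1,2,3\}$. Let $\Sigma$ consist of the three lines $E_i$ given by $z_i=z_i'=0$ and the six lines $\ell_{ij}$ given by $z_i=z_j'=0$. Denote the corresponding coordinates by $e_i$ and $p_{ij}$. We have
$$\dv(z_i)=E_i+\ell_{ij}+\ell_{il},\qquad \dv(z_i')=E_i+\ell_{ji}+\ell_{li},$$
$$\dv(t)=E_1+E_2+E_3.$$
Note that $z_i-z_i'=(r'-r)t$. It follows that $t$ and the functions $u_i=z_i/z_i'$ identify $\ov V$ with the variety
$$t\not=0,\qquad u_1u_2u_3=r/r',\qquad u_1,u_2,u_3\not=1.$$
Hence $\Sigma$ is admissible, and $\ov k[V]^*/\ov k^*$ is generated by $t$, the $z_i$ and the $z_i'$.

Let $t_0$, $c_i$, $c_i'$ be the values of $t$, $z_i$, $z_i'$ at $v_0$. They are non-zero, and $c_1c_2c_3/c_1'c_2'c_3'=r/r'$. Put $d=(r'-r)t_0$. The equations (\ref{T}) are
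$$z_i=c_ie_ip_{ij}p_{il},\qquad z_i'=c_i'e_ip_{ji}p_{li},\qquad t=t_0e_1e_2e_3.$$
These expressions satisfy $r'z_1z_2z_3=rz_1'z_2'z_3'$ identically. So they define a point of $V$ precisely when $z_i-z_i'=(r'-r)t$ for all $i$. Thus $\T_V\simeq W\cap M$, where $W\subset\A^\Sigma\simeq\A^9$ is the zero set of the forms
\begin{align*}
q_1&=c_1p_{12}p_{13}-c_1'p_{21}p_{31}-d\,e_2e_3,\\
q_2&=c_2p_{21}p_{23}-c_2'p_{12}p_{32}-d\,e_1e_3,\\
q_3&=c_3p_{31}p_{32}-c_3'p_{13}p_{23}-d\,e_1e_2.
\end{align*}
The group $\Gamma$ permutes these forms up to sign, so their span $Q$ is defined over $k$.

Let us show that $W$ is geometrically irreducible of dimension $6$. This is true of $W\cap M\simeq\T_V$, since $\dim V=3$ and $\dim S_0=9-6=3$. Every component of $\ov W$ has dimension at least $6$, so it is enough to check that $\dim(W\setminus M)\leq5$.

On the locus $e_1=0$ the forms $q_2,q_3$ become non-proportional irreducible quadratic forms in the $p_{ij}$. They define a variety of dimension $4$ in $\A^6$, and over each of its points $q_1=0$ is a curve in the $(e_2,e_3)$-plane. This locus therefore has dimension $5$. On the locus where $p_{12}=0$ and $e_1e_2e_3\not=0$, the equations $q_1=q_2=0$ force $p_{21}p_{31}p_{23}\not=0$, and determine $p_{31}$ and $p_{23}$ in terms of $p_{21}$ and the $e_i$. Then $q_3=0$ is a line in the $(p_{32},p_{13})$-plane, and the dimension is again $5$. The remaining cases are obtained by permuting the indices.

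By Lemma \ref{line}, $W$ contains a $2$-dimensional subspace $\Lambda$ defined over $k$, on which the nine coordinates are pairwise non-proportional. We verify the conditions of Proposition \ref{three} for $q=\la_1q_1+\la_2q_2+\la_3q_3$.

(a) If $\la_1\not=0$, the restriction of $q$ to $e_1=p_{23}=p_{32}=0$ is $\la_1q_1$, which has rank $6$. The same applies to the other indices. Next, $q$ is the sum of a form in the $e_i$, whose determinant is a non-zero multiple of $\la_1\la_2\la_3$, and a bilinear pairing between $(p_{12},p_{23},p_{31})$ and $(p_{13},p_{21},p_{32})$. The determinant of this pairing is $\la_1\la_2\la_3(c_1c_2c_3-c_1'c_2'c_3')$. The last factor is non-zero because $r\not=r'$. So a general $q$ is non-degenerate.

(b) Suppose that all partial derivatives of $q$ vanish at a non-zero point of $\ov\Lambda$. At most one coordinate of this point is zero. The derivatives with respect to the $e_i$ give $\la_je_l+\la_le_j=0$ for all $j\not=l$. If $e_1e_2e_3\not=0$, the three numbers $\la_i/e_i$ are pairwise opposite, and hence all zero. If, say, $e_1=0$, then $\la_1=0$. The derivatives with respect to $p_{12}$ and $p_{13}$ then give $\la_2c_2'p_{32}=\la_3c_3'p_{23}=0$. In both cases $q=0$.

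(c) Let $v\in W(\ov k)$ be the vector with $e_1=1$ and all other coordinates $0$. Then $\beta_v(q,w)=-d(\la_2e_3(w)+\la_3e_2(w))$. This pairing has rank $2$, since $e_2$ and $e_3$ are independent on $\ov\Lambda$.

(d) The forms $q_i$ vanish on the $3$-dimensional subspace on which all coordinates other than $e_1,p_{23},p_{32}$ are zero. The set of lines $\{E_1,\ell_{23},\ell_{32}\}$ is preserved by the stabilizer in $\Gamma$ of the first singular point. Hence this subspace is defined over the cubic field $L$.

By Proposition \ref{three} the variety $W$ is rational, and so is $\T$. QED

\medskip

This completes the proof of Theorem \ref{main}.

\begin{cor} \label{c1}
Let $X$ be a singular del Pezzo surface of degree $d\geq3$ with Du Val singularities over $k$. Let $\T$ be a universal torsor over the smooth locus $U$ of $X$, with $\T(k)\not=\emptyset$. Then $\T$ is stably rational. In particular, if $k$ is a number field, then $\T$ satisfies weak approximation.
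\end{cor}
{\em Proof} We argue by induction on $d$, the case $d=3$ being Theorem \ref{main}. Let $d\geq4$. The minimal resolution $\tilde X$ has a $k$-point. It is birational to a smooth del Pezzo surface of degree at least $4$, or to a conic bundle with at most four singular fibres. Hence it is unirational (\cite{M}, Thms. 29.4 and 30.1, and \cite{KM}, Cor. 8).

We can therefore choose a point $p\in U(k)$ which lies on no negative curve of $\tilde X\times_k\ov k$, and is different from the image of a given $k$-point of $\T$. The blowing-up $X'$ of $X$ at $p$ is a del Pezzo surface of degree $d-1$ with the same singularities. For its smooth locus $U'$ we have $\Pic\ov{U'}=\Pic\ov U\oplus\Z$. Take the fibre product over $U'$ of the pull-back of $\T$ and the $\G_m$-torsor of the exceptional curve. This is a universal torsor over $U'$ with a $k$-point, and it is birational to $\T\times\A^1$. The induction hypothesis applies to it. The last statement holds for any smooth stably rational variety. QED

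\medskip

Finally, we return to equation (\ref{norm}).

\begin{cor} \label{c2}
Let $q$ be a non-degenerate ternary quadratic form over $k$. Let $L$ be an \'etale $k$-algebra of degree $6$ such that $q$ is isotropic over every field factor of $L$. If the variety $q(u)=\N_{L/k}(m)\not=0$ has a $k$-point, then its product with $\A^3$ is rational.
\end{cor}
{\em Proof} The conic $q=0$ is isomorphic to $\P^1$ over every factor of $L$, so it contains a closed subscheme isomorphic to ${\rm Spec}\,L$. This subscheme is cut out by a cubic form $f$. The surface $u_0q(u)+f(u)=0$ has exactly one singular point, a node, and $q$ vanishes to order one along each of the six lines through it.

Let $(a,m_0)$ be a $k$-point of our variety. Take the universal torsor which is trivial over the point of the surface with $u=a$. By Lemma \ref{eq} it has a dense open subset given by $q(u)=\la^2q(a)\N_{L/k}(m)\not=0$, for some $\la\in k^*$. Since $q(a)=\N_{L/k}(m_0)$, rescaling $u$ and $m$ identifies this subset with our variety. Now apply Theorem \ref{main}. QED

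\medskip

\noindent{\it Remark} Although the cubic surface in this proof is rational, the torsor need not have a rational section. For $k={\mathbb R}$, $L={\mathbb C}^3$ and $q=u_1^2+u_2^2+u_3^2$, a section would express $q$ as a sum of two squares in ${\mathbb R}(u_1,u_2,u_3)$. This is impossible, because $-1$ is not a square in the function field of the cone $q=0$.

\end{document}
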